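# Curvature Flows of Continuous Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every continuous graph moving by a uniformly parabolic curvature flow is locally Lipschitz, with an explicit interior gradient estimate. The speed may be fully nonlinear, and it may depend on the normal with an arbitrarily large Lipschitz constant. No symmetry, convexity or variational structure is assumed, and the dimension is arbitrary.

The result also holds for powers $\alpha\le1$ of these speeds, and for a class of degenerate quasilinear equations. It fails for every power $\alpha>1$.

We use the estimate to solve the Cauchy and Dirichlet problems with continuous initial data.

## 1. Preface

### Mean curvature flow and its anisotropic relatives

Ecker and Huisken [9] and Evans and Spruck [10] showed that the gradient of a graph moving by mean curvature can be estimated locally. The optimal dependence on the height was found by Colding and Minicozzi [6].

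The problem is harder when the speed depends on the normal. Differentiating the equation produces a drift as large as the curvature, and the curvature is not known to be bounded.

Clutterbuck [4] treated anisotropic mean curvature flow in two ways. Her double coordinate method allows any anisotropy, but it needs periodicity or boundary conditions. It was developed further with Andrews [1]. Her interior estimate ([4, Chapter 9], see also [5]) requires the anisotropy to have a reflection symmetry and small third derivatives.

For stationary graphs, Simon [16] gave a general theory based on integration by parts. Caffarelli and Wang [3] obtained gradient estimates for fully nonlinear geometric equations by normal perturbation. We claim no priority for the stationary case.

### Results

Theorem 3.3 is an interior estimate that needs neither of Clutterbuck's restrictions, nor any divergence structure. Suppose that, on a ball of radius $4R$, the solution changes by at most $M$ over distances at most $r\le M$. If $M\le\varepsilon R$, then on the ball of radius $R$ a flow without forcing satisfies
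$$|Du|\le\frac Mr\exp\left(4+CM^{1+1/\alpha}t^{-1/\alpha}\right).$$
The scale $r$ may be as small as we please, so every continuous solution meets the hypothesis. In particular, continuous viscosity solutions of smooth quasilinear curvature flows are smooth.

In Chapter 4 we show that every continuous entire graph has an evolution that is instantly Lipschitz, on a neighbourhood of the initial time slice. When $\alpha=1$ the solution exists for all time for a large class of data. This class contains every sum of a bounded continuous function and a function whose gradient is $e^{o(|x|^2)}$.

### What is not proved

The estimate falls short of the one for mean curvature flow in one respect: we have not removed the condition $M\le\varepsilon R$, and we do not know whether it is necessary. For this reason we do not obtain solutions for all time from entire data of arbitrary growth.

### Sources of the method

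The doubling of coordinates is due to Kružkov [13], and we use the cross derivatives as in [4]. Two ideas come from the method of Ishii and Lions [11]: bounding each of two Hessians by the trace of their difference, and passing through a Hölder estimate to reach a Lipschitz estimate. Barles [2] used viscosity methods for interior gradient bounds for the mean curvature equation. Barriers exponential in the height go back to Korevaar [12].

We localise by translating one copy of the graph vertically by a variable amount. Where the graph is steep, this hardly changes the normal. The error caused by the anisotropy then has the same order as the diffusion in the vertical direction, multiplied by the square of the slope of the translation.

## 2. Curvature flows and parabolic equations

### 2.1 Curvature flows

For $p\in\mathbb R^n$ put
$$v(p)=\sqrt{1+|p|^2},\qquad \gamma_p=(I+p\otimes p)^{-1/2}=I-\frac{p\otimes p}{v(1+v)},\qquad A(p,X)=\frac{\gamma_pX\gamma_p}{v(p)}.$$
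The eigenvalues of $A(Du,D^2u)$ are the principal curvatures of the graph of $u$. Matrices carry the operator norm. Given two gradients $p$ and $q$, we write
$$\mu=|p-q|/v(q).$$
The derivative of $\gamma_p$ is $O(1/v)$. Hence, if $\mu\le\frac12$,
$$|\gamma_p-\gamma_q|\le C_0\mu,\qquad |v(p)-v(q)|\le\mu v(q).\tag{2.1}$$

By a *curvature flow* we mean an equation
$$u_t=v(Du)\,f\big(G(Du,A(Du,D^2u),t)\big),\qquad f(z)=|z|^{\alpha-1}z,\quad 0<\alpha\le1.\tag{2.2}$$
Here $G$ is continuous, and there are constants $0<\lambda\le\Lambda$ and $k\ge0$ such that
$$\begin{gathered}
\lambda\operatorname{tr}W\le G(p,A+W,t)-G(p,A,t)\le\Lambda\operatorname{tr}W\quad\text{for }W\ge0,\\
|G(p,0,t)|\le\Lambda k,\\
|G(p,A,t)-G(q,A,t)|\le\Lambda(|A|+k)\mu\quad\text{for }\mu\le\tfrac12.
\end{gathered}\tag{2.3}$$

**Example 1:** Let $\bar F$ be homogeneous of degree one on $\mathbb R^{n+1}$ and $C^3$ away from the origin, with $D^2\bar F(\nu)$ positive definite on $\nu^\perp$. Put $F(p)=\bar F(-p,1)$ and $\nu=(-p,1)/v$. Anisotropic mean curvature flow, with a Lipschitz mobility $m_0>0$ and a Lipschitz forcing $c_0$, is
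$$u_t=v\left(m_0(\nu)\operatorname{tr}\big(D^2F(Du)D^2u\big)+c_0(\nu)\right).$$
The map $E_p\xi=(\gamma_p\xi,\ p\cdot\xi/v)$ is an isometry onto $\nu^\perp$, and
$$\operatorname{tr}(D^2F\,D^2u)=\operatorname{tr}\big(E_p^TD^2\bar F(\nu)E_p\,A\big).$$
Both $\nu$ and $E_p$ have derivatives of size $O(1/v)$, so (2.3) holds. The flow in [4] has $m_0=\bar F$ and $c_0=0$.

**Example 2:** In Example 1 we may replace $D^2\bar F$ by any Lipschitz field of positive definite forms on the tangent spaces of the sphere. In general the resulting flow is not variational.

**Example 3:** The conditions (2.3) are preserved by suprema and infima, so they allow speeds that are neither convex nor concave. With $G=\operatorname{tr}A$, equation (2.2) is flow by a power of the mean curvature, with no assumption on its sign.

### 2.2 Degenerate quasilinear equations

We also treat
$$u_t=\operatorname{tr}\big(\sigma\sigma^T(Du,t)D^2u\big)+b(Du,t),\tag{2.4}$$
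where the $n\times n$ matrix $\sigma$ and the function $b$ are continuous. We assume that, for some $P\ge1$,
$$|\sigma^T(p,t)\xi|^2\ge\lambda\,\frac{(p\cdot\xi)^2}{|p|^4}\qquad\text{for }|p|\ge P\text{ and all }\xi.\tag{2.5}$$
This is the degeneracy condition under which periodic solutions are estimated in [4, Chapter 5]. It requires no diffusion along level sets. We add that
$$|\sigma|\le\Lambda,\qquad|\sigma(p,t)-\sigma(q,t)|\le\Lambda\mu\ \text{ for }\mu\le\tfrac12,\qquad|b(p,t)-b(q,t)|\le\Lambda k|p-q|.\tag{2.6}$$
We set $\alpha=1$ for (2.4), and $P=1$ for (2.2).

### 2.3 Viscosity solutions

Both equations have the form $u_t=\Phi(Du,D^2u,t)$, where $\Phi$ is continuous and nondecreasing in the Hessian. A *solution* will always mean a continuous viscosity solution. Locally uniform limits of solutions are solutions.

We use two results from [7], valid for any such $\Phi$. The first is Theorem 8.3 there, applied to $u-\psi$ and $-u$.

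**Theorem 2.1 (Maximum principle in double coordinates).** *Let $u$ be a solution. Suppose that*
$$Z(x,y,t)=u(x,t)-u(y,t)-\phi(|x-y|,t)-\psi(x,t)$$
*has an interior local maximum at which $d=|x-y|>0$, and near which $\phi$ and $\psi$ are smooth. At this point put*
$$e=\frac{x-y}d,\quad\Pi=I-e\otimes e,\quad q=\phi'e,\quad p=q+D\psi,\quad H=\phi''e\otimes e+\frac{\phi'}d\Pi.$$
*For each $\eta>0$ there are symmetric matrices $X$, $Y$ such that*
$$\phi_t+\psi_t\le\Phi(p,X,t)-\Phi(q,Y,t)$$
*and, for all $\xi,\zeta\in\mathbb R^n$,*
$$X(\xi,\xi)-Y(\zeta,\zeta)\le(H+\eta H^2)(\xi-\zeta,\xi-\zeta)+D^2\psi(\xi,\xi).$$

The second is Theorem 8.2 of [7], together with Perron's method.

**Theorem 2.2 (Comparison and existence).** *On a bounded domain or a flat torus, a subsolution that lies below a supersolution on the parabolic boundary lies below it everywhere. If the two are continuous and agree on the parabolic boundary, then there is a unique solution with those boundary values.*

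For smooth periodic data $u_0$ we may use $u_0\pm Ct$ on any bounded time interval. Approximation and comparison then give a unique periodic solution for all continuous periodic data.

## 3. An interior gradient estimate

In this chapter, $c$, $C$ and numbered constants depend only on $n$, $\alpha$, $\lambda$ and $\Lambda$.

### 3.1 Reduction to an inequality in one dimension

We have no bound for the curvature at a maximum of $Z$. The first lemma shows that if the curvature is large, then the gain from ellipticity is also large.

**Lemma 3.1.** *Let $G$ satisfy (2.3), let $\mu\le\frac12$, and write $v=v(q)$. Suppose that $J>0$, $m\ge0$ and*
$$X(\xi,\xi)-Y(\zeta,\zeta)\le J|\xi-\zeta|^2+m|\xi|^2\qquad\text{for all }\xi,\zeta.$$
*Put*
$$E=m+2C_0^2J\mu^2,\qquad B_1=\gamma_pX\gamma_p-EI,\qquad B_2=\gamma_qY\gamma_q,\qquad S=\operatorname{tr}(B_2-B_1).$$
*Then $B_1\le B_2$. Moreover, the numbers $G_1=G(p,A(p,X),t)$ and $G_2=G(q,A(q,Y),t)$ satisfy*
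$$|G_1|+|G_2|\le C\Gamma,\qquad v(G_2-G_1)\ge\lambda S-CE-C\mu v\Gamma,$$
*where $\Gamma=(S+E+\sqrt{JS})/v+k$.*

**Proof:** Take $\xi=\gamma_pa$ and $\zeta=\gamma_qa'$. By (2.1),
$$B_1(a,a)-B_2(a',a')\le2J|a-a'|^2.$$
The choice $a'=a$ gives $B_1\le B_2$. Next take $|a|=1$ and $a'=(1+\tau)a$, so that
$$-(2\tau+\tau^2)B_2(a,a)\le S+2J\tau^2.$$
If $0<|\tau|\le1$ and $\tau$ has the opposite sign to $B_2(a,a)$, this gives
$$|B_2(a,a)|\le S/|\tau|+2J|\tau|.$$
We optimise over $\tau$ and use $|B_2-B_1|\le S$ to find
$$|B_1|+|B_2|\le C(S+\sqrt{JS}).$$

Now $A(p,X)=(B_1+EI)/v(p)$ and $A(q,Y)=B_2/v$. Both have norm at most $C\Gamma$, which gives the bound for $G_1$ and $G_2$. Also
$$|A(p,X)-B_1/v|\le CE/v+C\mu\Gamma,$$
so by (2.3),
$$|G_1-G(q,B_1/v,t)|\le CE/v+C\mu\Gamma.$$
Finally, ellipticity gives $G_2-G(q,B_1/v,t)\ge\lambda S/v$. ∎

**Lemma 3.2.** *There are positive constants $\theta_0$, $C_1$ and $c_1$ with the following property. Let $u$ solve (2.2) or (2.4). At a maximum point as in Theorem 2.1, write*
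$$s=\phi',\qquad\kappa=-\phi''/s^2,\qquad\theta=|D\psi|,\qquad m=|D^2\psi|.$$
*Suppose that $s\ge P$, $\kappa>0$, $\theta\le\theta_0$, $\psi_t\ge0$ and*
$$\kappa\ge C_1\left(m+\theta k+\frac{\theta^2}{sd}\right).\tag{3.1}$$
*Then*
$$\phi_t\le-c_1\kappa\left(\frac\kappa s+\sqrt{\frac\kappa{sd}}+k\right)^{\alpha-1}.\tag{3.2}$$

**Proof:** With $\eta$ small, Theorem 2.1 gives
$$X(\xi,\xi)-Y(\zeta,\zeta)\le-\frac{\kappa s^2}2\big(e\cdot(\xi-\zeta)\big)^2+\frac{2s}d|\Pi(\xi-\zeta)|^2+m|\xi|^2.\tag{3.3}$$
Write $v=v(q)$. Then $s\le v\le\sqrt2\,s$ and $\mu=\theta/v$.

*Curvature flows.* Apply Lemma 3.1 with $J=2s/d$. To bound $S$ from below, use (3.3) with $\xi=\gamma_pe$ and $\zeta=-\gamma_qe=-e/v$. The vector $\xi-\zeta$ differs from $2e/v$ by at most $C_0\mu$. If $C_0\theta_0\le1$, its component along $e$ is at least $1/v$, so the right side of (3.3) is at most $-\kappa/4+E$. Therefore
$$S\ge(B_2-B_1)(e,e)\ge\kappa/4.$$

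Put
$$\Gamma_0=\frac Ss+\sqrt{\frac S{sd}}+k.$$
By (3.1),
$$E\le m+\frac{C\theta^2}{sd}\le\frac{CS}{C_1},\qquad\theta\Gamma_0\le\left(\theta_0+\frac2{\sqrt{C_1}}+\frac4{C_1}\right)S.$$
So $E$ and $\theta\Gamma_0$ are as small a fraction of $S$ as we wish, once $\theta_0$ is small and $C_1$ is large. In particular $\Gamma\le2\Gamma_0$, and Lemma 3.1 gives
$$v(G_2-G_1)\ge\lambda S/2,\qquad|G_1|+|G_2|\le C\Gamma_0.$$

Since $\alpha\le1$, we have $f(G_2)-f(G_1)\ge c\Gamma_0^{\alpha-1}(G_2-G_1)$. It follows that
$$\begin{aligned}
\phi_t&\le v(p)f(G_1)-vf(G_2)\\
&\le\theta|f(G_1)|-v\big(f(G_2)-f(G_1)\big)\\
&\le\Gamma_0^{\alpha-1}(C\theta\Gamma_0-cS)\le-\tfrac c2S\,\Gamma_0^{\alpha-1}.
\end{aligned}$$
The quantity $S\Gamma_0^{\alpha-1}=S^\alpha(S/\Gamma_0)^{1-\alpha}$ increases with $S$. Replacing $S$ by $\kappa/4$ gives (3.2).

*Quasilinear equations.* By (2.5), the rule $\sigma^T(q)\xi\mapsto\sqrt\lambda\,(e\cdot\xi)/s$ defines a linear functional of norm at most one. So $\sqrt\lambda\,e/s$ is the image under $\sigma(q)$ of a vector of length at most one. Choose an orthonormal basis $w_1,\dots,w_n$ with $\sigma(q)w_1=\beta e$, where $\beta\ge\sqrt\lambda/s$.

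Use (3.3) with $\xi=\sigma(p)w_i$ and $\zeta=\pm\sigma(q)w_i$, taking the minus sign only for $i=1$. In each case $|\Pi(\xi-\zeta)|\le\Lambda\theta/s$. For $i=1$ we also have $e\cdot(\xi-\zeta)\ge\sqrt\lambda/s$, provided $\Lambda\theta_0\le\sqrt\lambda$. Summing over $i$ and using (2.6),
$$\phi_t\le-\frac{\lambda\kappa}2+C\left(m+\frac{\theta^2}{sd}+\theta k\right)\le-\frac{\lambda\kappa}4$$
when $C_1$ is large. This is (3.2). ∎

### 3.2 Description of two barriers

For $z\ge0$ write $\omega=e^z-1$, and put
$$\chi_1(z)=\omega^2,\qquad\chi_2(z)=\omega+\omega^{3/2}.$$
Their derivatives are
$$\begin{aligned}
\chi_1'&=2\omega(1+\omega),&\chi_1''&=2(1+\omega)^2+\chi_1',\\
\chi_2'&=(1+\tfrac32\sqrt\omega)(1+\omega),&\chi_2''&=\tfrac34\omega^{-1/2}(1+\omega)^2+\chi_2'.
\end{aligned}$$
For $z>0$ both functions satisfy
$$\chi\le\chi'\le\chi'',\qquad\chi'\le3e^{2z}.$$
The ratios $Q_i=\chi_i\chi_i''/(\chi_i')^2$ are
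$$Q_1=\frac12+\frac{\chi_1}{\chi_1'},\qquad Q_2=\frac{3\sqrt\omega(1+\sqrt\omega)}{4(1+\frac32\sqrt\omega)^2}+\frac{\chi_2}{\chi_2'},$$
and so
$$\tfrac12\le Q_1\le2,\qquad\tfrac15\min(1,\sqrt\omega)\le Q_2\le2.\tag{3.4}$$

Given $M>0$ and $0<r\le M/P$, define
$$L(t)=\frac1M+k+\left(\frac{16M}{\alpha c_1t}\right)^{1/\alpha}.$$
This function is decreasing, and
$$16M|L_t|<c_1L^{1+\alpha}.\tag{3.5}$$
For $i=1,2$, the barrier $h=\phi_i(d,t)$ is defined implicitly by
$$d=g(h,t):=re^{-4LM}\chi_i(Lh).$$
Since $g(M,t)\le3re^{-2LM}<r$, we have $\phi_i(r,t)>M$. Also $g(M,t)\to0$ as $t\to0$.

Now consider a point where $0<h\le M$, and let $K=\sqrt{g_{hh}/g}\ge L$. In the notation of Lemma 3.2,
$$\frac1s=g_h\le3rLe^{-2LM}\le\frac rM,\qquad\kappa=\frac{g_{hh}}{g_h}\ge L,\qquad\kappa sd=Q_i,\qquad\frac\kappa{sd}=K^2.\tag{3.6}$$
In particular $s\ge P$.

We claim that (3.2) is false at every such point. We have $\kappa/s=K\sqrt{Q_i}/s\le2K$ and $k\le K$. So the right side of (3.2) is at most
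$$-c_1sd\,K^2(4K)^{\alpha-1}\le-\tfrac14c_1sd\,L^{1+\alpha}.$$
On the other hand, $g_t/g=L_t(h\chi_i'/\chi_i-4M)\le4M|L_t|$. Hence, by (3.5),
$$\phi_t=-sg_t\ge-4M|L_t|\,sd>-\tfrac14c_1sd\,L^{1+\alpha}.$$
This proves the claim.

### 3.3 The estimate

**Theorem 3.3 (Interior gradient estimate).** *There are constants $\varepsilon\in(0,1)$ and $C$, depending only on $n$, $\alpha$, $\lambda$ and $\Lambda$, with the following property. Let $u$ solve (2.2) or (2.4) on $B_{4R}\times(0,T)$. Suppose that*
$$|u(x,t)-u(y,t)|\le M\qquad\text{whenever }|x-y|\le r,$$
*where $0<r\le M/P$ and $M\le\varepsilon R$. Then $u(\cdot,t)$ is Lipschitz on $B_R$ for $0<t<T$, and there*
$$|Du|\le\frac Mr\exp\left(4+4kM+CM^{1+1/\alpha}t^{-1/\alpha}\right).$$

**Proof:** It is enough to prove the estimate on slightly shorter time intervals and pass to the limit. So we may assume that $u$ is continuous on $B_{4R}\times[0,T]$.

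We show that
$$u(x_0,t)-u(y,t)\le\phi_i(|x_0-y|,t)\qquad\text{for }|x_0-y|\le r,\tag{3.7}$$
first for $i=1$ and $x_0\in B_{2R}$, and then for $i=2$ and $x_0\in B_R$.

For $\eta>0$ put
$$\psi(x,t)=\frac{M|x-x_0|^2}{R^2}+\frac\eta{T-t}.$$
Consider $Z$, with $\phi=\phi_i$, on the region where $|x-x_0|\le R$ and $|x-y|\le r$. If $Z\le0$ for every $\eta$, then (3.7) follows.

We have $Z\le0$ when $x=y$, when $|x-y|=r$, and when $|x-x_0|=R$. As $t\to T$, $Z\to-\infty$. Wherever $Z>0$ we have $\phi_i<M$, that is, $|x-y|<g(M,t)$. By uniform continuity, it follows that $\limsup_{t\to0}\sup Z\le0$.

So if $Z$ is positive somewhere, it has a positive interior maximum, at which $0<h<M$. By (3.6), at that point
$$\theta\le2\varepsilon,\qquad m=\frac{2M}{R^2}\le2\varepsilon^2\kappa,\qquad\theta k\le2\varepsilon\kappa,\qquad\frac{\theta^2}{sd}=\frac{\theta^2}{Q_i}\kappa.$$
It is now enough to show that
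$$\theta^2\le30\varepsilon^2Q_i.\tag{3.8}$$
Indeed, for small $\varepsilon$, Lemma 3.2 then applies and gives (3.2), which we showed to be false in Section 3.2.

For $i=1$, (3.8) is immediate from (3.4). This proves (3.7) for $i=1$.

For $i=2$, (3.8) is again immediate if $\omega=e^{Lh}-1\ge1$. Suppose that $\omega<1$. The point $x$ lies in $B_{2R}$, so we may use (3.7) with $i=1$ and centre $x$. Since $Z>0$ and $LM\ge1$,
$$\begin{aligned}
\frac{M|x-x_0|^2}{R^2}&<u(x,t)-u(y,t)\le\phi_1(d,t)=\frac1L\log\left(1+\sqrt{e^{4LM}d/r}\right)\\
&\le M\sqrt{\chi_2(Lh)}\le M\sqrt{2\omega}.
\end{aligned}$$
Therefore
$$\theta^2=\frac{4M^2|x-x_0|^2}{R^4}\le4\varepsilon^2\sqrt{2\omega}\le30\varepsilon^2Q_2.$$
This proves (3.7) for $i=2$.

Finally, $\chi_2(z)\ge z$, so
$$\phi_2(d,t)\le\frac{e^{4LM}}{rL}\,d\le\frac Mre^{4LM}d.$$
Inserting the value of $L$ gives the estimate. ∎

**Remark:** For mean curvature flow, the examples in [6] show that the term $M^2/t$ in the exponent has the correct order.

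### 3.4 Regularity of continuous solutions

**Corollary 3.4.** *Every solution of (2.2) or (2.4) on an open subset of $\mathbb R^n\times\mathbb R$ is locally Lipschitz in space, locally uniformly in time. If the equation has the form*
$$u_t=a^{ij}(Du)D_{ij}u+b(Du),$$
*with smooth coefficients and $a^{ij}$ positive definite, then every solution is smooth.*

**Proof:** Take a compactly contained cylinder of radius $4R$ and put $M=\varepsilon R$. By uniform continuity, Theorem 3.3 applies with some small $r$.

For the second statement, suppose that $|Du|<K$ on a small cylinder. Change the coefficients for $|p|>K$ so that they remain smooth and parabolic, with $a^{ij}=\delta^{ij}$ and $b=0$ for large $p$. Then $u$ also solves the new equation.

A smooth, uniformly parabolic equation of this form has a classical solution on a cylinder for any continuous data on the parabolic boundary, and this solution is smooth in the interior ([14, Chapter VI], [15, Chapter XII]). Taking $u$ as the data, Theorem 2.2 identifies the classical solution with $u$. ∎

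The restriction on the power cannot be relaxed.

**Proposition 3.5.** *Let $\alpha>1$ and $G=\operatorname{tr}A$. Then (2.2) has a continuous periodic solution that is not Lipschitz at any time in some interval $(0,t_1)$.*

**Proof:** It is enough to take $n=1$. Put $\beta=(\alpha-1)/(2\alpha)$. Let $u$ be the solution with continuous, odd, periodic data equal to $2x^\beta$ on $[0,1]$. By uniqueness $u(0,t)=0$, and by continuity $u(1,t)\ge1$ for a short time.

Let $w=a(t)x^\beta$, where $a(0)=1$ and $a'=-(a\beta)^{1-2\alpha}(1-\beta)^\alpha$. While $a>0$,
$$w_t=-w_x^{1-3\alpha}|w_{xx}|^\alpha\le-v^{1-3\alpha}|w_{xx}|^\alpha=vf(w_{xx}/v^3).$$
So $w$ is a subsolution on $(0,1)$. By Theorem 2.2, $u(x,t)-u(0,t)\ge a(t)x^\beta$ for a short time. Since $\beta<1$, $u$ is not Lipschitz. ∎

## 4. Existence of solutions with continuous initial data

In this chapter the equation is a curvature flow (2.2), defined for all $t\ge0$.

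### 4.1 Displacement estimates

As in [4], we compare with shrinking spheres. Put
$$V(\rho)=2\big(\Lambda(n/\rho+k)\big)^\alpha,\qquad\tau(\rho)=\rho/V(\rho).$$
Note that $\tau(\rho)\to\infty$ as $\rho\to\infty$.

**Lemma 4.1.** *If $u$ is a solution on $\mathbb R^n\times[t_0,\infty)$, then*
$$\operatorname*{osc}_{\overline B_\rho(x_0)\times[t_0,\,t_0+\tau(\rho)]}u\le\operatorname*{osc}_{B_{2\rho}(x_0)}u(\cdot,t_0)+6\rho.$$

**Proof:** Let $z_0=\sup_{B_{2\rho}(x_0)}u(\cdot,t_0)+3\rho$. Consider the ball with centre $(x_0,z_0)$ and radius $2\rho-V(\rho)(t-t_0)$. At time $t_0$ it lies strictly above the graph.

Suppose that it first touches the graph at a time when its radius is at least $\rho$. By Corollary 3.4 the graph is locally Lipschitz, so the contact is in the open lower hemisphere. This hemisphere has normal speed $V(\rho)$, while on it $f(G)\le V(\rho)/2$. This contradicts the subsolution property of $u$.

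Hence $u\le z_0$ on the stated cylinder. The lower bound is proved in the same way. ∎

### 4.2 An estimate with a weight

When $\alpha=1$, we can control the oscillation at small scales even for data that grow very quickly. The next lemma plays the part of the preservation of polynomial gradient growth in [8].

**Lemma 4.2.** *Let $\alpha=1$. There is a constant $C_2=C_2(n,\lambda,\Lambda)$ with the following property. Let $u$ be a periodic solution on $\mathbb R^n\times[0,T]$, and let $M_0>0$. Let $N(x,t)$ be a smooth function that tends to infinity with $|x|$, uniformly in $t$, and satisfies*
$$N_t>C_2\left(|DN|^2+|D^2N|+k|DN|\right).$$
*Suppose that*
$$u(x,t)-u(y,t)\le M_0+e^{N(x,t)}|x-y|\tag{4.1}$$
*holds when $|x-y|=1$, and also when $t=0$ and $|x-y|\le1$. Then it holds whenever $|x-y|\le1$.*

**Proof:** Suppose not. For small $\eta>0$, the function
$$u(x,t)-u(y,t)-M_0-e^N|x-y|-\frac\eta{T-t}$$
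has a positive supremum on $|x-y|\le1$. Where this function is positive, $|x-y|$ is bounded below by uniform continuity, and so $x$ is bounded. The supremum is therefore attained at a point with $0<d<1$ and $0<t<T$.

Let $J$ be the value of $e^N/d$ at this point. Everywhere,
$$e^N|x-y|\le\frac J2|x-y|^2+\frac{e^{2N}}{2J},$$
with equality at the maximum. So Theorem 2.1 applies with
$$\phi=\frac J2|x-y|^2,\qquad\psi=\frac{e^{2N}}{2J}+\frac\eta{T-t}.$$
We obtain
$$de^NN_t\le\Phi(p,X,t)-\Phi(q,Y,t),\qquad X(\xi,\xi)-Y(\zeta,\zeta)\le2J|\xi-\zeta|^2+m|\xi|^2,$$
where $|q|=e^N$ and
$$|p-q|=de^N|DN|,\qquad J\mu^2\le de^N|DN|^2,\qquad m\le de^N(2|DN|^2+|D^2N|).$$
For large $C_2$ this contradicts the assumption on $N$, provided that
$$\Phi(p,X,t)-\Phi(q,Y,t)\le C\left(m+J\mu^2+k|p-q|\right).\tag{4.2}$$

To prove (4.2), suppose first that $\mu\le\mu_0$, a small constant. By Lemma 3.1, with $2J$ in place of $J$, the left side is at most
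$$-\lambda S+CE+C\mu\left(S+E+\sqrt{JS}+kv\right).$$
The terms containing $S$ are absorbed by $-\lambda S$, at the cost of $CJ\mu^2$. This gives (4.2).

If $\mu>\mu_0$, we use only $X\le(2J+m)I$ and $Y\ge-2JI$. The left side of (4.2) is then at most $C(J+m)+\Lambda k(v(p)+v(q))$. Since $J\le J\mu^2/\mu_0^2$ and $v(p)+v(q)\le C|p-q|$, (4.2) follows again. ∎

### 4.3 Entire graphs

**Theorem 4.3.** *Let $u_0$ be any continuous function on $\mathbb R^n$. Then (2.2) has a solution with initial data $u_0$ on a neighbourhood of $\mathbb R^n\times\{0\}$ in $\mathbb R^n\times[0,\infty)$. There is a solution on the whole of $\mathbb R^n\times[0,\infty)$ in each of the following cases:*

*(a) $\operatorname{osc}_{B_1(x)}u_0=o(|x|)$ as $|x|\to\infty$;*

*(b) $\alpha=1$, and there is $M_0>0$ such that for every $\delta>0$ and some $C_\delta$,*
$$|u_0(x)-u_0(y)|\le M_0+C_\delta e^{\delta|x|^2}|x-y|\qquad\text{whenever }|x-y|\le1.$$

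*For $t>0$ these solutions have the regularity given by Corollary 3.4.*

**Proof:** Let $\pi_j$ fold $\mathbb R^n$ onto the cube $[-j,j]^n$ by repeated reflection in its faces. This map is periodic and 1-Lipschitz, it is the identity on the cube, and $|\pi_jx|\le|x|$. Let $u^j$ be the periodic solution with data $u_0\circ\pi_j$.

It is enough to bound $|Du^j|$ for $t>0$, locally uniformly on the required set and for all large $j$. Lemma 4.1 then gives equicontinuity in time, and also at $t=0$. A subsequence therefore converges to a solution with data $u_0$.

*Arbitrary data.* Given $x_0$, choose $\rho$ so small that
$$\operatorname{osc}_{B_{2\rho}(x)}u_0+6\rho\le\varepsilon\qquad\text{for all }x\in B_4(x_0).$$
By Lemma 4.1, Theorem 3.3 applies to $u^j$ for large $j$, with $R=1$, $M=\varepsilon$, $r=\rho$ and $T=\tau(\rho)$. The union of the cylinders $B_1(x_0)\times[0,\tau(\rho))$ is the required neighbourhood.

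For the remaining cases, fix $T$ and choose $\rho\ge1$ with $\tau(\rho)\ge T$.

*Case (a).* The quantity
$$M=\sup_{x\in B_{4R}}\operatorname{osc}_{B_{2\rho}(x)}u_0+6\rho$$
is $o(R)$. For every large $R$ and then all large $j$, Lemma 4.1 shows that Theorem 3.3 applies with this $M$ and $r=\rho$.

*Case (b).* Take $\beta>C_2(4+k)$, $\delta=e^{-\beta T}$ and
$$N=N_0+\delta e^{\beta t}(1+|x|^2).$$
Since $\delta e^{\beta t}\le1$ on $[0,T]$, this function satisfies the differential inequality in Lemma 4.2.

The data $u_0\circ\pi_j$ satisfy (b) with the same constants as $u_0$. Using (b) with $\delta/2$ along a chain of unit steps, and then Lemma 4.1, we find
$$|u^j(x,t)-u^j(y,t)|\le C'e^{\delta|x|^2}\qquad\text{for }|x-y|=1,\ t\le T,$$
with $C'$ independent of $j$. So for a large $N_0\ge0$, Lemma 4.2 gives (4.1) for every $u^j$.

Theorem 3.3 now applies with $M=M_0+1$, any $R\ge M/\varepsilon$, and $r$ equal to the infimum of $e^{-N}$ over $B_{4R}\times[0,T]$. ∎

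### 4.4 The Dirichlet problem

**Theorem 4.4.** *Let $k=0$, let $\Omega$ be bounded and strictly convex, and let $u_0\in C(\overline\Omega)$. Then (2.2) has a unique solution $u\in C(\overline\Omega\times[0,\infty))$ that equals $u_0$ on the parabolic boundary. In $\Omega\times(0,\infty)$ it has the regularity given by Corollary 3.4.*

**Proof:** Suppose first that $u_0$ is smooth. Affine functions are solutions, since $k=0$. So the convex envelope $u_-$ of $u_0$ is a subsolution, and the concave envelope $u_+$ is a supersolution. By strict convexity of $\Omega$, both are continuous on $\overline\Omega$ and equal $u_0$ on $\partial\Omega$.

On any bounded time interval, apply Theorem 2.2 to $\max(u_-,u_0-Ct)$ and $\min(u_+,u_0+Ct)$, with $C$ large. For continuous data, approximate $u_0$ uniformly by smooth functions. The corresponding solutions converge uniformly, by comparison. Uniqueness also follows from comparison. ∎
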